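\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmqe}{Theorem \ref{thm:qe}}
\newtheorem*{cordec}{Corollary \ref{cor:dec}}
\newtheorem*{thmtest}{Theorem \ref{thm:test}}
\newtheorem*{thmbf}{Theorem \ref{thm:bf}}
\newtheorem*{corapp}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\title[The Positive Theory of Groups Acting on Hyperbolic Spaces]{Elimination of Universal Quantifiers and the Positive Theory of Groups Acting on Hyperbolic Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that over an acylindrically hyperbolic group $G$ every positive formula is effectively equivalent to a Diophantine one. Hence, for finitely generated $G$, the positive theory with constants is decidable if and only if systems of equations are. If the finite radical of $G$ is trivial, the Diophantine formula does not depend on $G$, and a universal quantifier in a positive formula only needs to be tested on a fixed finite subset of $G$. Such finite test sets exist in all partially commutative groups as well.

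We also extend Merzlyakov's theorem to all groups with an action on a hyperbolic space that satisfies the condition of Bestvina and Fujiwara. In particular, there are finitely presented simple groups with the same positive theory as a free group.
\end{abstract}

\maketitle

\section{Introduction}

One of the aims of the model theory of groups is to reduce first-order questions about a group to questions about equations over it. For positive sentences over a non-abelian free group this was done by Merzlyakov \cite{Mer}: the existential variables of a true sentence can be taken to be words in the preceding universal ones. Such words are called \emph{formal solutions}. Makanin \cite{Mak} then showed that the positive theory of a free group is decidable.

In \cite{CK}, Casals-Ruiz and Kazachkov construct formal solutions over non-abelian directly indecomposable partially commutative groups, and deduce that the positive theory of every partially commutative group is decidable. Decidability of the positive theory with constants is also known for classes of graph products \cite{DL}, for classes of groups that split over finite subgroups \cite{LS}, and for torsion-free hyperbolic groups \cite{KM}.

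Non-abelian directly indecomposable partially commutative groups are acylindrically hyperbolic, as are non-elementary hyperbolic groups, most mapping class groups and $\mathrm{Out}(F_n)$, $n\ge 2$, see \cite{Osin}. An acylindrically hyperbolic group $G$ has a largest finite normal subgroup $E(G)$, its \emph{finite radical}. Andr\'e and Fruchter \cite{AF} obtained formal solutions over all such groups. These solutions lie in an extension of $G$, and their theorem does not bound them as the constants vary. Our first result eliminates universal quantifiers inside $G$ itself, from formulas with free variables. We call a formula \emph{Diophantine} if it is positive and existential.

\begin{thmqe}
Given a positive formula $\Phi(Z)$ and an integer $e\ge 1$, one can compute a Diophantine formula $\Phi^*(Z,W)$ with the following property. Every acylindrically hyperbolic group $G$ with $|E(G)|=e$ contains a tuple $w$, independent of $\Phi$, such that
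$$
G\models \forall Z\,\bigl(\Phi(Z)\leftrightarrow\Phi^*(Z,w)\bigr).
$$
If $e=1$, then the tuple $W$ is empty.
\end{thmqe}

This determines exactly when the decidability theorem of \cite{CK} extends to an acylindrically hyperbolic group.

\begin{cordec}
The positive theory with constants of a finitely generated acylindrically hyperbolic group $G$ is decidable if and only if the solvability of finite systems of equations over $G$ is decidable. In particular, it is decidable for every non-elementary hyperbolic group, with or without torsion.
\end{cordec}

The simplest way to remove a universal quantifier is to replace it by a finite conjunction. In Section \ref{sec:test} we show that this can be done.

\begin{thmtest}
Let $G$ be an acylindrically hyperbolic group with $E(G)=1$ and let $\Phi(x,Z)$ be a positive formula. Then there is a finite set $D\subset G$, of size bounded in terms of $\Phi$ alone, such that
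$$
G\models\forall Z\,\Bigl(\forall x\,\Phi(x,Z)\leftrightarrow\bigwedge_{g\in D}\Phi(g,Z)\Bigr).
$$
\end{thmtest}

When $G$ has no involutions, the proof uses Sela's theorem that free groups are stable \cite{Sela8}. When $G$ has involutions, it uses instead the stability of free products, proved in his preprint \cite{Sela10}. In the Appendix we deduce that all partially commutative groups have finite test sets. No other result of the paper depends on stability. We do not know whether the hypothesis $E(G)=1$ can be removed from Theorem \ref{thm:test}.

A group has \emph{trivial positive theory} if every positive sentence without constants that holds in it holds in all groups. This property was established for a wide class of groups acting on trees in \cite{CGN}, for acylindrically hyperbolic groups in \cite{AF}, and for certain Tarski monsters in \cite{CFH}. In Section \ref{sec:triv} we prove it for actions on arbitrary hyperbolic spaces, with no properness assumption. The equivalence relation in the statement is that of Bestvina and Fujiwara \cite{BF}, recalled in Section \ref{sec:prelim}.

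\begin{thmbf}
If a group acts on a geodesic hyperbolic space with two independent inequivalent loxodromic elements, then its positive theory is trivial.
\end{thmbf}

The theorem applies to the identity component of the diffeomorphism group of a closed orientable surface of positive genus, and to the finitely presented simple Kac--Moody groups of Caprace and Fujiwara \cite{CF}. This answers two questions of \cite{CGKN}: whether a finitely presented simple group can have trivial positive theory, and whether the groups of \cite{CF} do.

All three theorems rest on Proposition \ref{prop:mark}, a geometric form of the step in \cite{Mer,CK} in which a variable is inserted into the marked subwords of a solution. The insertion map is modelled on the counting quasimorphisms of \cite{BF}. To make it exactly multiplicative on finitely many given pairs we vary a threshold, in the spirit of the canonical representatives of Rips and Sela \cite{RS}. Real trees and the shortening argument are not needed for this.

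\section{Preliminaries}\label{sec:prelim}

\subsection{Positive formulas}

A formula is \emph{positive} if it is built from equations by means of $\wedge,\vee,\exists,\forall$. It is \emph{primitive} if it has the form $\exists Y\,(S(Y,Z)=1)$, where $S$ is a finite system. A \emph{Diophantine} formula is a finite, possibly empty, disjunction of primitive formulas. Diophantine formulas are preserved by homomorphisms, and up to logical equivalence they are closed under $\wedge,\vee,\exists$. Formulas have no constants unless we say so; constants can always be treated as values of further free variables.

For a normal subgroup $K$ of $G$ and a finite set $T$ put
$$
G_K[T]=\langle G,T\mid [t,k]=1,\ t\in T,\ k\in K\rangle .
$$
Thus $G_1[T]=G*F(T)$ and $G_G[T]=G\times F(T)$.

\subsection{Groups acting on hyperbolic spaces}

Let $G$ act by isometries on a geodesic $\delta$-hyperbolic space $(X,d)$ with base point $o$. We write $(x|y)_p$ for the Gromov product, so that $(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta$. We use the Morse lemma and the local-to-global property of quasi-geodesics freely.

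Let $\rho_p(x,y)$ be the infimum of $\sum_i \exp(-\eps(x_{i-1}|x_i)_p)$ over all chains $x=x_0,\dots,x_k=y$ with $k\ge1$. This function is symmetric, invariant under isometries, and satisfies the triangle inequality. We fix $\eps>0$ so small that
\begin{equation}\label{eq:vis}
\tfrac12\exp(-\eps(x|y)_p)\le\rho_p(x,y)\le \exp(-\eps(x|y)_p)\qquad(x,y,p\in X),
\end{equation}
see \cite[Proposition 5.16]{Vai}.

Two loxodromic elements $f,f'$ are \emph{independent} if they have no common limit point. They are \emph{equivalent}, $f\sim f'$, if there is $r$ such that for arbitrarily large $n$ there are $g\in G$ and $m>0$ with $d(go,o)\le r$ and $d(gf^no,f'^mo)\le r$. In other words, $G$ moves arbitrarily long segments of the axis of $f$ close to the axis of $f'$, preserving orientation. This is an equivalence relation \cite{BF}, and $f\sim f'$ implies $f^{-1}\sim f'^{-1}$.

\begin{defn}\label{def:sep}
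Let $K$ be normal in $G$. A tuple $(f_i)$ of loxodromic elements is \emph{$K$-separated} if $\langle f_i\rangle K\cap\langle f_j\rangle K=K$ for $i\ne j$, and for every $r$ there is $n(r)$ such that
$$
d(go,o)\le r,\quad d(gf_i^no,f_j^mo)\le r,\quad |n|,|m|\ge n(r)
$$
imply that $i=j$, $nm>0$ and $g\in\langle f_i\rangle K$.
\end{defn}

\begin{lemma}\label{lem:sep}\
\begin{enumerate}
\item If $G$ has two independent inequivalent loxodromic elements, then it has $G$-separated tuples of every finite length.
\item An acylindrically hyperbolic group $G$ has an action with $E(G)$-separated tuples of every finite length whose entries centralise $E(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \cite[Proposition 2]{BF}, there are loxodromic elements $f_1,f_2,\dots$ with $f_i\not\sim f_i^{-1}$ and $f_i\not\sim f_j^{\pm1}$ for $i\ne j$. For $K=G$ this is all that the definition asks.

(2) Take a non-elementary acylindrical action on a hyperbolic Cayley graph \cite{Osin}. The maximal elementary subgroup $E(f)$ of a loxodromic element $f$ consists of all $g$ with $gf^kg^{-1}=f^l$ for some $k,l\ne0$, see \cite[Corollary 6.6]{DGO}. By \cite[Lemmas 5.5 and 5.6]{Hull}, there are arbitrarily many loxodromic elements $f_i$ such that $E(f_i)=\langle f_i\rangle\times E(G)$ and no two of them have conjugate non-trivial powers. The condition on intersections follows.

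For the other condition we argue as in \cite[Proposition 6]{BF}. Let $u=f_i^{\pm1}$, $v=f_j^{\pm1}$ and suppose that $d(go,o)\le r$ and $d(gu^no,v^mo)\le r$ with $n,m>0$. By the Morse lemma there are $r'$ and integers $l(k)$, $0\le k\le n$, such that $d(gu^ko,v^{l(k)}o)\le r'$, and $l(k+M)>l(k)$ once $M$ is large. The bounds do not depend on $g,n,m$.

Put $g_k=v^{-l(k)}gu^k$ for $0\le k\le n-M$. Then $d(g_ko,o)\le r'$. Moreover, $g_ku^Mo$ is $r'$-close to a point $v^lo$, $l>0$, whose distance from $o$ differs from $d(o,u^Mo)$ by at most $2r'$. So the elements $g_0^{-1}g_k$ move $o$ and $u^Mo$ by an amount bounded independently of $M$. Fix $M$ large. By acylindricity the number of distinct $g_k$ is bounded, so for large $n$ two of them coincide. Then $g$ conjugates a non-trivial power of $u$ to a power of $v$. Hence $i=j$ and $g\in\langle f_i\rangle\times E(G)$. As $g$ commutes with $u$, we get $d(u^no,v^mo)\le2r$, which forces $u=v$ for large $n$.
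\end{proof}

\section{Marking in Hyperbolic Spaces}\label{sec:mark}

Fix a $K$-separated tuple $(f_1,\dots,f_{2N})$ and an integer $Q\ge1$. Write $a_i=f_{2i-1}$ and $b_i=f_{2i}$. Given exponents $n_1,\dots,n_N$, put $v_i=a_i^{n_i}b_i^{n_i}$. The aim of this section is to prove the following.

\begin{prop}\label{prop:mark}
There is $n_0$ such that for all $n_1,\dots,n_N\ge n_0$ and every set of at most $Q$ pairs of elements of $G$ there are a set $B\subset\{1,\dots,N\}$ with $|B|\le9Q$ and a map $\varphi:G\to G_K[t_1,\dots,t_N]$ with the following properties:
\begin{enumerate}
\item $\varphi(gg')=\varphi(g)\varphi(g')$ for the given pairs $(g,g')$, and $\varphi(g^{-1})=\varphi(g)^{-1}$ for all $g$;
\item the retraction onto $G$ that kills all the $t_i$ sends $\varphi(g)$ to $g$;
\item $\varphi(g)$ lies in the subgroup generated by $G$ and those $t_i$ for which $d(o,v_io)\le2d(o,go)$;
\item $\varphi(v_iv_{i+1}\cdots v_j)=\tilde v_i\tilde v_{i+1}\cdots\tilde v_j$ for $i\le j$, where $\tilde v_k=a_k^{n_k}t_kb_k^{n_k}$ if $k\notin B$ and $\tilde v_k=v_k$ if $k\in B$.
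\end{enumerate}
\end{prop}

We shall increase $n_0$ finitely many times. None of the constants below depends on the exponents $n_i\ge n_0$ or on the given pairs.

\subsection{Gates}

By Definition \ref{def:sep} with $g=1$, the sequences $f_k^{-n}o$ and $f_{k+1}^no$ converge to distinct points of $\partial X$. So, for large $n_0$, the points $uo$, where $u$ runs over the prefixes of the word $v_1\cdots v_N$ in the $f_k$, form a quasi-geodesic with uniform constants. Hence there is $C_0$ such that
\begin{equation}\label{eq:C0}
(w|w'')_{w'}\le C_0\quad\text{whenever $w,w',w''$ are such points, in this order.}
\end{equation}
Put $\theta_0=\frac16\exp(-\eps C_0)$.

\begin{defn}
A \emph{gate} is a triple $\gamma=(h,i,\eta)$ with $h\in G$, \emph{type} $i\in\{1,\dots,N\}$ and \emph{sign} $\eta=\pm1$. Its \emph{vertices} are
$$
ha_i^{-n_i}o,\ \dots,\ ha_i^{-1}o,\ ho,\ hb_io,\ \dots,\ hb_i^{n_i}o,
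$$
taken in this order if $\eta=1$ and in the reverse order if $\eta=-1$. We denote the first vertex by $p$ and the last by $q$. The \emph{centre} of $\gamma$ is $ho$, its \emph{label} is $ht_i^\eta h^{-1}$, and its \emph{opposite} is $\bar\gamma=(h,i,-\eta)$. For $x,y\in X$ put
$$
\mu(\gamma;x,y)=\min\{\rho_p(x,q),\rho_q(p,y)\}.
$$
The gate is \emph{visible} for $(x,y)$ if $\mu(\gamma;x,y)\ge\theta_0$.
\end{defn}

The function $\mu$ is $G$-invariant and $\mu(\bar\gamma;y,x)=\mu(\gamma;x,y)$.

Let $\gamma$ be visible for $(x,y)$. By \eqref{eq:vis}, both $(x|q)_p$ and $(p|y)_q$ are at most $C_1=\eps^{-1}\log(1/\theta_0)$. We may assume that $d(p,q)>2C_1+\delta$. Then $(q|y)_p=d(p,q)-(p|y)_q>C_1+\delta$, so $(x|y)_p\le C_1+\delta$. Similarly $(x|y)_q\le C_1+\delta$. Consequently there is a constant $r\ge C_0+C_1$ such that all vertices of $\gamma$ lie within $r$ of any geodesic $[x,y]$. Any two points $w,w'$ within $r$ of $[x,y]$ satisfy
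\begin{equation}\label{eq:near}
d(w,w')\le|d(x,w)-d(x,w')|+4r,\qquad d(x,w)+d(w,y)\le d(x,y)+2r.
\end{equation}
If a vertex $w$ precedes a vertex $w'$ on $\gamma$, then $d(x,w)\le d(x,p)+d(p,w)$ and $d(x,w')\ge d(x,p)+d(p,q)-2C_1-d(w',q)$. Together with \eqref{eq:C0} this gives
\begin{equation}\label{eq:order}
d(x,w')-d(x,w)\ge d(w,w')-4r.
\end{equation}

Let $d_0=\max_kd(o,f_ko)$. Choose $R$ and then $\ell$ so that
\begin{equation}\label{eq:const}
R>2d_0+4r,\quad \frac{R-2d_0}{d_0}\ge n(2d_0+4r),\quad \ell\ge10R,\quad \frac{3Q}{\exp(\eps\ell)-1}<\theta_0.
\end{equation}
Finally, take $n_0$ so large that $d(o,f_k^no)\ge\ell+4r$ for all $k$ and all $n\ge n_0$.

The \emph{shadow} of a gate visible for $(x,y)$ is the interval $[d(x,p),d(x,q)]\subset\mathbb R$. The number $d(x,ho)$ cuts it into two \emph{halves}, one belonging to $a_i$ and the other to $b_i$. By \eqref{eq:order}, each half has length at least $\ell$.

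\begin{lemma}\label{lem:twin}
Suppose that two gates are visible for $(x,y)$ and that their shadows overlap in length at least $3R$. Then they have the same type, sign and label, and their centres are at distance at most $2R$.
\end{lemma}

\begin{proof}
Let the gates be $(h,i,\eta)$ and $(h',i',\eta')$. Suppose first that a half of the first shadow, belonging to $f$, and a half of the second, belonging to $f'$, share an interval of length $R$. We claim that
\begin{equation}\label{eq:half}
f=f',\qquad \eta=\eta',\qquad h'^{-1}h\in\langle f\rangle K.
\end{equation}
Choose vertices $hf^ko$ and $h'f'^lo$ whose distances from $x$ are within $d_0$ of the left end of this interval. Choose $hf^{k+n}o$ and $h'f'^{l+m}o$ in the same way for the right end. Then $|n|,|m|\ge(R-2d_0)/d_0$, and by \eqref{eq:order} the signs of $n$ and $m$ are $\eta$ and $\eta'$. By \eqref{eq:near}, the element $g=f'^{-l}h'^{-1}hf^k$ satisfies
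$$
d(go,o)\le 2d_0+4r,\qquad d(gf^no,f'^mo)\le2d_0+4r.
$$
So \eqref{eq:half} follows from Definition \ref{def:sep}.

Now let $s=d(x,ho)$ and $s'=d(x,h'o)$, with $s\le s'$, say. These numbers cut the intersection of the shadows into at most three pieces, one of which has length at least $R$. By \eqref{eq:half}, $i=i'$ and $\eta=\eta'$. The right half $[s,s+\beta]$ of the first shadow and the left half $[s'-\alpha,s']$ of the second then belong to different elements, so they overlap in length less than $R$. This length is
$$
\min\{\alpha,\ \beta,\ s+\beta-(s'-\alpha),\ s'-s\},
$$
and the first three entries are at least $3R$. Hence $s'-s<R$, and $d(ho,h'o)\le2R$ by \eqref{eq:near}. Moreover, the two left halves overlap in length at least $R$, and so do the two right halves. Thus $h'^{-1}h\in\langle a_i\rangle K\cap\langle b_i\rangle K=K$, and the labels agree.
\end{proof}

Call two gates \emph{twins} if their centres are at distance at most $2R$. If two shadows overlap in length less than $3R$, then their left ends, their cut points and their right ends come in the same order, and differ by more than $2\ell-3R>\ell$. So, among the gates visible for $(x,y)$, twins are exactly the pairs in Lemma \ref{lem:twin}. Being twins is an equivalence relation on these gates. It has finitely many classes, which are linearly ordered by distance from $x$. By \eqref{eq:near}, distance from $y$ gives the reverse order.

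\subsection{Cancellation in a product of two elements}

Given $B\subset\{1,\dots,N\}$ and $\theta\in(2\theta_0,3\theta_0)$, call a gate \emph{active} for $(x,y)$ if its type is not in $B$ and $\mu(\gamma;x,y)>\theta$. Let $\kappa(x,y)$ be the product of the labels of the twin classes of active gates, one factor for each class, in order of increasing distance from $x$. For all $x,y\in X$ and $g\in G$ we have
\begin{equation}\label{eq:equiv}
\kappa(y,x)=\kappa(x,y)^{-1},\qquad\kappa(gx,gy)=g\,\kappa(x,y)\,g^{-1}.
\end{equation}

\begin{lemma}\label{lem:cocycle}
Given at most $Q$ triples $(x,y,z)$ of points of $X$, one can choose $\theta$ and $B$, with $|B|\le9Q$, so that $\kappa(x,y)\kappa(y,z)=\kappa(x,z)$ for each of them.
\end{lemma}

\begin{proof}
Consider one of the triples. Put $m_x=(y|z)_x$, and define $m_y,m_z$ likewise, so that $m_x+m_y=d(x,y)$. Call a gate visible for $(x,y)$ \emph{early} if $d(x,q)\le m_x-\ell$, \emph{late} if $d(y,p)\le m_y-\ell$, and \emph{central} otherwise. A gate is late for $(x,y)$ if and only if its opposite is early for $(y,x)$. A late gate has $d(x,p)\ge m_x+\ell$. So early gates precede late ones and are not their twins.

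We first choose $B$. By \eqref{eq:near}, the shadow of a central gate meets the interval $[m_x-\ell,m_x+\ell+2r]$. Shadows of gates of different types overlap in length less than $3R$. Among four such shadows, the gap between the first and the last is therefore at least $4\ell-9R>2\ell+2r$. So central gates have at most three types. Let $B$ consist of the types of the central gates on all sides of all the given triples. Then $|B|\le9Q$, and every active gate on one of these sides is early or late.

We now choose $\theta$. If a gate satisfies $d(x,q)\le m_x-j\ell$, then $(y|z)_q\ge j\ell$, and hence
\begin{equation}\label{eq:decay}
|\mu(\gamma;x,y)-\mu(\gamma;x,z)|\le\rho_q(y,z)\le \exp(-\eps j\ell).
\end{equation}
Let $\mathcal A_x$ be the set of gates that are visible for both $(x,y)$ and $(x,z)$ and satisfy $d(x,q)\le m_x-\ell$. Since $\exp(-\eps\ell)<\theta_0$, it contains all early active gates of both pairs, whatever the value of $\theta$.

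Number the twin classes of $\mathcal A_x$ as $\mathcal C_1,\mathcal C_2,\dots$, starting with the one farthest from $x$. Every gate in $\mathcal C_j$ has $d(x,q)\le m_x-j\ell$. By \eqref{eq:decay}, the suprema of $\mu(\,\cdot\,;x,y)$ and $\mu(\,\cdot\,;x,z)$ over $\mathcal C_j$ differ by at most $\exp(-\eps j\ell)$. Exclude all values of $\theta$ in the closed interval between them. Doing this for every $j$ and every vertex of every triple, we exclude a set of measure at most $3Q\sum_{j\ge1}\exp(-\eps j\ell)$. By \eqref{eq:const}, some $\theta\in(2\theta_0,3\theta_0)$ remains.

For this $\theta$, a class $\mathcal C_j$ contains a gate active for $(x,y)$ if and only if it contains one active for $(x,z)$. Let $\omega_x$ be the product of the labels of these classes in order of increasing distance from $x$, and define $\omega_y,\omega_z$ likewise. Then
$$
\kappa(x,y)=\omega_x\omega_y^{-1},\qquad\kappa(y,z)=\omega_y\omega_z^{-1},\qquad\kappa(x,z)=\omega_x\omega_z^{-1},
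$$
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mark}]
Apply Lemma \ref{lem:cocycle} to the triples $(o,go,gg'o)$ and put $\varphi(g)=\kappa(o,go)\,g$. Property (1) follows from \eqref{eq:equiv}, and (2) is clear. If a gate of type $i$ is visible for $(o,go)$, then $4r\le d(o,v_io)=d(p,q)\le d(o,go)+2r$. This gives (3).

For (4), let $g=v_i\cdots v_j$ and $h_k=v_i\cdots v_{k-1}a_k^{n_k}$, $i\le k\le j$. By \eqref{eq:vis} and \eqref{eq:C0}, the gates $\gamma_k=(h_k,k,1)$ satisfy $\mu(\gamma_k;o,go)\ge3\theta_0>\theta$. Their shadows tile $[0,d(o,go)]$. The shadow of any visible gate meets this interval in length at least $2\ell-r\ge6R$, so it overlaps one of the tiles in length at least $3R$. Thus every visible gate is a twin of some $\gamma_k$, and $\kappa(o,go)=\prod_{k\notin B}h_kt_kh_k^{-1}$. This is (4).
\end{proof}

We shall use the proposition in the following form. Let $N=k(9Q+1)$, and split $1,\dots,N$ into $k$ consecutive \emph{blocks} of size $9Q+1$. Let $g_j$ be the product of the $v_i$ over the $j$-th block.

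\begin{cor}\label{cor:mark}
Let $n_1,\dots,n_N\ge n_0$, and let a tuple $h$ in $G$ satisfy a system $S(h)=1$ of total length at most $Q$. Then there is a map $\varphi:G\to G_K[t_1,\dots,t_k]$ such that:
\begin{enumerate}
\item $S(\varphi(h))=1$;
\item killing all the $t_j$ sends $\varphi(g)$ to $g$;
\item $\varphi(g)$ lies in the subgroup generated by $G$ and those $t_j$ for which some $i$ in the $j$-th block has $d(o,v_io)\le2d(o,go)$;
\item $\varphi(g_j)=u_jt_ju_j'$, where $u_j,u_j'\in\langle f_1,\dots,f_{2N}\rangle$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:mark} to the pairs formed by the value of a prefix of an equation and the value of the next letter. Note that $\varphi(1)=1$. Each block contains an index outside $B$. Keep one such letter $t_i$ in each block, kill the others, and renumber.
\end{proof}

\section{Formal Solutions}\label{sec:formal}

The first part of the next theorem is essentially due to Andr\'e and Fruchter \cite[Theorems 1.11 and 5.1]{AF}, whose proof is different. The $y_j$ may be tuples of variables.

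\begin{theorem}\label{thm:formal}
Let $\Theta$ be quantifier-free and suppose that
$$
G\models\forall x_1\exists y_1\dots\forall x_k\exists y_k\ \Theta(x_1,y_1,\dots,x_k,y_k).
$$
\begin{enumerate}
\item Let $G$ be acylindrically hyperbolic, let $E=E(G)$, and allow constants from $G$ in $\Theta$. Then $\Theta(t_1,q_1,\dots,t_k,q_k)$ holds in $G_E[t_1,\dots,t_k]$ for some $q_j$ in $G_E[t_1,\dots,t_j]$.
\item Let $G$ act on a geodesic hyperbolic space with two independent inequivalent loxodromic elements, and let $\Theta$ be positive and without constants. Then $\Theta(t_1,q_1,\dots,t_k,q_k)$ holds in $F(t_1,\dots,t_k)$ for some $q_j$ in $F(t_1,\dots,t_j)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $K=E$ in the first case and $K=G$ in the second. Write $\Theta$ as a disjunction of systems of equations and inequations, of total length at most $Q$. Take a $K$-separated tuple of length $2k(9Q+1)$ from Lemma \ref{lem:sep}.

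We choose the exponents one block at a time. Suppose that $g_1,h_1,\dots,g_{j-1},h_{j-1}$ have been substituted for the first variables and that the remaining sentence is true. Choose the exponents $n_i\ge n_0$ of the $j$-th block so that $d(o,v_io)>2d(o,go)$ whenever $g$ is a constant of $\Theta$ or an entry of $h_1,\dots,h_{j-1}$. This defines $g_j$. Then choose $h_j$ so that the remaining sentence is still true.

In the end $(g_1,h_1,\dots,g_k,h_k)$ satisfies one of the disjuncts of $\Theta$. Apply Corollary \ref{cor:mark} to its equations, including the constants in the tuple $h$. By (2) and (3), $\varphi$ fixes the constants and $\varphi(h_j)$ lies in $G_K[t_1,\dots,t_j]$. It preserves the equations by (1) and the inequations by (2). Hence
$$
G_K[t_1,\dots,t_k]\models\Theta\bigl(u_1t_1u_1',\varphi(h_1),\dots,u_kt_ku_k',\varphi(h_k)\bigr).
$$
In the first case $u_j,u_j'$ centralise $E$. So $t_j\mapsto u_jt_ju_j'$ defines an automorphism that fixes $G$ and preserves each $G_E[t_1,\dots,t_j]$, and we apply its inverse. In the second case we project $G\times F(t_1,\dots,t_k)$ onto the free group.
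\end{proof}

\section{Positive Theory of Acylindrically Hyperbolic Groups}\label{sec:pos}

\subsection{Reduction to virtually free groups}

In this subsection $G$ is an arbitrary group, $E$ is a finite normal subgroup of $G$, and $H=G_E[T]$. We treat the syllables of elements of $H$ as letters, only boundedly many of which matter for a given system. This idea comes from the work of Diekert and Lohrey \cite{DL} and Lohrey and S\'enizergues \cite{LS}.

Let $\Psi(x,Z)$ be a primitive formula. After adding unknowns we may assume that each of its equations has the form $u_1u_2u_3=1$, where the $u_i$ are variables or their inverses. Replace each such equation by the three equations
$$
u_i=p_ic_ip_{i+1}^{-1}\qquad(i\in\BZ/3\BZ),
$$
with new existentially quantified variables $p_i$ and new free variables $c_i$. Call the resulting formula $\Psi^\triangle(x,Z,C)$. A value $c$ of the tuple $C$ is \emph{closed} if $c_1c_2c_3=1$ for each of the original equations. In any group,
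\begin{equation}\label{eq:sound}
\text{if $c$ is closed, then }\Psi^\triangle(x,z,c)\text{ implies }\Psi(x,z).
\end{equation}

Put $\bar G=G/E$, so that $H/E=\bar G*F(T)$. Define
$$
\Gamma=\bigl\langle\, [g],\ g\in\bar G\ \big|\ [1]=1,\ [g][g^{-1}]=1\,\bigr\rangle*F(T).
$$
This is a free product of cyclic groups of order two or infinity, and it maps onto $H/E$ by $[g]\mapsto g$. Every $u\in H/E$ has a unique reduced form $g_0\tau_1g_1\cdots\tau_ng_n$, where $g_i\in\bar G$, $\tau_i\in T^{\pm1}$, and no subword $\tau\,1\,\tau^{-1}$ occurs. Put $\lambda(u)=[g_0]\tau_1[g_1]\cdots\tau_n[g_n]$.

Let $\hat H\le H\times\Gamma$ be the fibre product over $H/E$, and let $\pi:\hat H\to H$ be the projection. Put $\Lambda(h)=(h,\lambda(hE))$. Then $\pi\Lambda(h)=h$ and $\Lambda(h^{-1})=\Lambda(h)^{-1}$.

\begin{lemma}\label{lem:lift}
If $H\models\Psi(x,z)$, then $\hat H\models\Psi^\triangle(\Lambda x,\Lambda z,\Lambda c)$ for some closed tuple $c$ of elements of $G$.
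\end{lemma}

\begin{proof}
Fix values of the unknowns and consider one equation $u_1u_2u_3=1$. Put $w_1=1$, $w_2=u_1$, $w_3=u_1u_2$. In the Bass--Serre tree of $H$, whose vertices are the cosets of $G$, let $m$ be the median of the vertices $w_iG$. Choose $p_i\in H$ such that $w_ip_iG=m$ and the last syllable $g_n$ of the reduced form of $p_iE$ is trivial. Then the elements $c_i=p_i^{-1}u_ip_{i+1}$ lie in $G$, and $c_1c_2c_3=1$.

The paths from $w_iG$ and $w_{i+1}G$ to $m$ have no common edge. So the reduced form of $u_iE$ is obtained by writing the syllable $c_iE$ between the reduced forms of $p_iE$ and $p_{i+1}^{-1}E$. Hence $\Lambda(u_i)=\Lambda(p_i)\Lambda(c_i)\Lambda(p_{i+1})^{-1}$, as one sees in each of the two coordinates.
\end{proof}

\begin{lemma}\label{lem:bound}
From a primitive formula $\Psi(x,Z)$ and $e\ge1$ one can compute $L$ with the following property. Let $|E|=e$ and let $z$ be a tuple in $G$. If $\Psi(t,z)$ holds in $G_E[t]$, then it has witnesses that are words over $G\cup\{t^{\pm1}\}$ with at most $L$ letters $t^{\pm1}$ each.
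\end{lemma}

\begin{proof}
Take $T=\{t\}$, and let $c$ be given by Lemma \ref{lem:lift}. Since $\hat H/E=\Gamma$, the group $\hat H$ is the amalgamated product over $E$ of the preimages of the cyclic factors of $\Gamma$. One of these preimages is $E\times\langle\Lambda t\rangle$, and $\pi$ maps all the others into $G$.

Each factor is obtained from $E$ by adding a generator $s$, relations $sgs^{-1}=\alpha(g)$ for $g\in E$, where $\alpha\in\mathrm{Aut}(E)$, and possibly a relation $s^2=g_0$ with $g_0\in E$. There are finitely many such data. Every entry of $\Lambda z$ and $\Lambda c$ lies in $E$ or in $Es^{\pm1}$ for one of the generators $s$.

Keep $E\times\langle\Lambda t\rangle$, one factor containing each entry of $\Lambda z$ and $\Lambda c$, and one factor for each set of data that occurs among the remaining factors. Let $H_0$ be the amalgamated product of the factors that we keep. Sending every discarded factor to a retained one with the same data gives a retraction $\hat H\to H_0$. So $\Psi^\triangle(\Lambda t,\Lambda z,\Lambda c)$ holds in $H_0$.

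The group $H_0$ is finitely generated and virtually free. Its presentation, together with the words that represent $\Lambda t,\Lambda z,\Lambda c$, belongs to a finite list that can be computed from $\Psi$ and $e$ alone. By \cite[Theorem 1]{DG}, there is an algorithm which, given a presentation of a hyperbolic group and a finite system of equations with constants, decides whether the system has a solution. Run it on $\Psi^\triangle$ for each member of the list, and find a solution by enumeration whenever there is one. Let $L$ be the largest number of letters $(\Lambda t)^{\pm1}$ in the words found. The solution found for $H_0$ is mapped by $\pi$ to the required witnesses, by \eqref{eq:sound}.
\end{proof}

\begin{prop}\label{prop:desc}
From a Diophantine formula $\Psi(x,Z)$ and $e\ge1$ one can compute a Diophantine formula $\Psi^\flat(Z,V)$ with the following property. If $G$ is any group, $v$ lists a normal subgroup $E$ of order $e$, and $z$ is a tuple in $G$, then
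$$
G_E[t]\models\Psi(t,z)\iff G\models\Psi^\flat(z,v).
$$
\end{prop}

\begin{proof}
We may assume that $\Psi$ is primitive. By Lemma \ref{lem:bound}, each unknown can be replaced by an expression $y_0t^{\eta_1}y_1\cdots t^{\eta_L}y_L$, where the $y_i$ range over $G$ and $\eta_i\in\{0,\pm1\}$. We take the disjunction over all choices of the exponents. It remains to express in $G$ that a word $w_0t^{\eta_1}w_1\cdots t^{\eta_n}w_n$ is trivial in $G_E[t]$, where now $\eta_i=\pm1$ and the $w_i$ are words in variables that range over $G$.

For $n=0$ this is an equation. For $n>0$, by Britton's lemma, the word is trivial if and only if for some $i$ with $\eta_i=-\eta_{i+1}$ we have $w_i\in E$ and the word obtained by deleting $t^{\eta_i}$ and $t^{\eta_{i+1}}$ is trivial. The condition $w_i\in E$ is a disjunction of $e$ equations, so we conclude by induction on $n$.
\end{proof}

\subsection{Elimination of universal quantifiers}

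\begin{theorem}\label{thm:qe}
Given a positive formula $\Phi(Z)$ and an integer $e\ge 1$, one can compute a Diophantine formula $\Phi^*(Z,W)$ with the following property. Every acylindrically hyperbolic group $G$ with $|E(G)|=e$ contains a tuple $w$, independent of $\Phi$, such that
$$
G\models \forall Z\,\bigl(\Phi(Z)\leftrightarrow\Phi^*(Z,w)\bigr).
$$
If $e=1$, then the tuple $W$ is empty.
\end{theorem}

\begin{proof}
Let $E=E(G)$. The centraliser $C_G(E)$ has index at most $e!$. Let $w$ consist of the elements of $E$ and of elements $r_1,\dots,r_{e!}$ that represent all its cosets. If $e=1$, we take all entries to be $1$ and omit them.

By induction on $\Phi$ it suffices to treat $\forall x\,\Psi(x,Z)$, where $\Psi$ is Diophantine and $Z$ may include $W$. We claim that
$$
G\models\forall x\,\Psi(x,z)\iff G_E[t]\models\bigwedge_i\Psi(r_it,z).
$$
The direct implication is Theorem \ref{thm:formal}(1), applied to the sentences $\forall x\,\Psi(r_ix,z)$. Conversely, every element of $G$ has the form $r_ig$ with $g\in C_G(E)$, and $t\mapsto g$ defines a retraction $G_E[t]\to G$. Now apply Proposition \ref{prop:desc} to the right-hand side.
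\end{proof}

\begin{cor}\label{cor:dec}
The positive theory with constants of a finitely generated acylindrically hyperbolic group $G$ is decidable if and only if the solvability of finite systems of equations over $G$ is decidable. In particular, it is decidable for every non-elementary hyperbolic group, with or without torsion.
\end{cor}

\begin{proof}
Solvability of a system is a positive sentence. Conversely, fix words that represent $w$. Theorem \ref{thm:qe} turns a positive sentence with constants into the assertion that one of finitely many explicit systems is solvable. For hyperbolic groups this is decidable by \cite{DG}.
\end{proof}

\subsection{Finite test sets}\label{sec:test}

Let $F_\omega$ be the free group of countable rank, and let $W_\omega$ be the free product of countably many groups of order two. The common theory of non-abelian free groups is stable \cite{Sela8}, so $F_\omega$ is stable. By \cite[Theorem 8.7]{Sela10}, a countable free product of uniformly stable groups is stable; in particular $F_\omega*W_\omega$ is stable. The second fact is used only when $G$ has involutions.

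We need the following property of a stable theory, see \cite[Chapter II, \S2]{Shelah}. For every formula $\psi(U;V)$ there is $\nu$ such that, for every infinite indiscernible set of tuples and every value of $V$, either fewer than $\nu$ of these tuples satisfy $\psi$, or fewer than $\nu$ of them satisfy $\neg\psi$.

\begin{lemma}\label{lem:many}
For every primitive formula $\Psi(x,Z)$ there is $M(\Psi)$ with the following property. Let $G$ be any group and let $z$ be a tuple in $H=G*F(T)$. If $H\models\Psi(t,z)$ for at least $M(\Psi)$ letters $t\in T$, then $H\models\forall x\,\Psi(x,z)$.
\end{lemma}

\begin{proof}
Here $E=1$, so $\hat H=\Gamma$ and $\Lambda=\lambda$. For each of the given letters $t$, Lemma \ref{lem:lift} provides a closed tuple $c^t$ in $G$ with $\Gamma\models\Psi^\triangle(t,\lambda z,\lambda c^t)$. Fix a generator of every cyclic factor $\langle[g]\rangle$ of $\Gamma$, and call these generators \emph{symbols}. Each entry of $\lambda c^t$ is trivial, a symbol, or the inverse of a symbol.

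Let $\nu$ be given. If $M(\Psi)$ is large, the sunflower lemma and the pigeonhole principle yield $t_1,\dots,t_\nu$ among the given letters such that
$$
\lambda c^{t_j}=P(u_j,v)\qquad(1\le j\le\nu).
$$
Here $v,u_1,\dots,u_\nu$ are pairwise disjoint tuples of distinct symbols, and the symbols in a given position of the $u_j$ all have the same order. The tuple $P$ consists of words of length at most one and does not depend on $j$. There are finitely many possibilities for $P$. We may therefore choose $\nu$ in advance so that it serves, in the stable groups above, for all the formulas
$$
\psi(x,U;Z,V)=\Psi^\triangle(x,Z,P(U,V)).
$$

Let $\Gamma_0$ be a product of finitely many of the cyclic factors of $\Gamma$ that contains all elements considered so far, witnesses included. Put $\Gamma'=\Gamma_0*F_\omega\cong F_\omega$ if $G$ has no involutions, and $\Gamma'=\Gamma_0*F_\omega*W_\omega\cong F_\omega*W_\omega$ otherwise. Using generators of the new factors, extend $(t_1,u_1),\dots,(t_\nu,u_\nu)$ to an infinite family of disjoint tuples with the same pattern of orders. Every permutation of the family is induced by an automorphism of $\Gamma'$, so the family is an indiscernible set.

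At least $\nu$ of its members satisfy $\psi(\,\cdot\,;\lambda z,v)$. Hence so does some member $(t',u')$ that consists of new generators. For any $h\in H$, the map $\pi|_{\Gamma_0}$ extends to a homomorphism $\Gamma'\to H$ with $t'\mapsto h$ and $u'\mapsto\pi(u_1)$. Thus $H\models\Psi^\triangle(h,z,c^{t_1})$, and $H\models\Psi(h,z)$ by \eqref{eq:sound}.
\end{proof}

\begin{theorem}\label{thm:test}
Let $G$ be an acylindrically hyperbolic group with $E(G)=1$ and let $\Phi(x,Z)$ be a positive formula. Then there is a finite set $D\subset G$, of size bounded in terms of $\Phi$ alone, such that
$$
G\models\forall Z\,\Bigl(\forall x\,\Phi(x,Z)\leftrightarrow\bigwedge_{g\in D}\Phi(g,Z)\Bigr).
$$
\end{theorem}

\begin{proof}
By Theorem \ref{thm:qe} we may assume that $\Phi=\bigvee_s\Psi_s$, where the $\Psi_s$ are primitive and do not depend on $G$. Put $k=1+\sum_sM(\Psi_s)$, and let $Q\ge1$ be at least $k$ times the total length of the equations in $\Phi$. Take a $1$-separated tuple of length $2k(9Q+1)$ and set all exponents equal to $n_0$. Let $D=\{g_1,\dots,g_k\}$, in the notation of Corollary \ref{cor:mark}.

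Suppose that $\Phi(g_j,z)$ holds for all $j$. For each $j$ choose a true disjunct and witnesses for it. Apply Corollary \ref{cor:mark} to all the resulting equations at once. Let $\alpha$ be the automorphism of $H=G*F(t_1,\dots,t_k)$ that fixes $G$ and sends $u_jt_ju_j'$ to $t_j$, and put $z'=\alpha\varphi(z)$. Then $H\models\Phi(t_j,z')$ for all $j$. So some $\Psi_s(\,\cdot\,,z')$ holds for at least $M(\Psi_s)$ letters, and $H\models\forall x\,\Phi(x,z')$ by Lemma \ref{lem:many}.

The composition of $\alpha^{-1}$ with the retraction that kills the $t_j$ is an epimorphism $H\to G$ sending $z'$ to $z$. Hence $G\models\forall x\,\Phi(x,z)$. The converse implication is trivial.
\end{proof}

\begin{rem}
Take $\Phi$ to be $[z_1,xz_2x^{-1}]=1$. By Theorem \ref{thm:formal}(1), $\forall x\,\Phi$ holds only if $z_1=1$ or $z_2=1$. So $G$ is a domain with respect to a fixed finite set of conjugating elements. For non-abelian directly indecomposable partially commutative groups this is proved in \cite{CK}, with an explicit set.
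\end{rem}

\section{Applications to Groups with Trivial Positive Theory}\label{sec:triv}

\begin{theorem}\label{thm:bf}
If a group acts on a geodesic hyperbolic space with two independent inequivalent loxodromic elements, then its positive theory is trivial.
\end{theorem}

\begin{proof}
Add dummy quantifiers to bring a true positive sentence to the form in Theorem \ref{thm:formal}(2). The words $q_j$ then witness the sentence in every group.
\end{proof}

\begin{cor}
The following groups have trivial positive theory:
\begin{enumerate}
\item the group $\mathrm{Diff}_0(S)$, where $S$ is a closed orientable surface of positive genus;
\item every group acting Weyl-transitively on a locally finite building of finite rank whose type is irreducible, non-spherical and non-affine.
\end{enumerate}
The second class contains the finitely presented simple Kac--Moody groups of \cite{CF}.
\end{cor}

\begin{proof}
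(1) The hypothesis of Theorem \ref{thm:bf} is verified in \cite{BHW} for the action on the fine curve graph.

(2) Let $(\Delta,d)$ be the CAT(0) realisation of the building. By \cite[Proposition 5.3]{CF}, the group contains rank one isometries $f,f'$, with axes $A,A'$, that are independent and inequivalent in $\Delta$. Thus the axes have no asymptotic rays, and the group does not move arbitrarily long segments of $A$ uniformly close to $A'$ preserving orientation. We transfer these properties to a hyperbolic space.

By \cite{PSZ}, $\Delta$ carries an invariant metric $\mathsf D$, bounded above by an affine function of $d$, such that $(\Delta,\mathsf D)$ is equivariantly roughly isometric to a geodesic hyperbolic space. Geodesics of $\Delta$ are uniform unparametrised rough geodesics for $\mathsf D$, and rank one isometries are loxodromic for $\mathsf D$.

The axis $A'$ is contracting \cite{BF2}: if the projections of $x$ and $y$ to $A'$ are far apart, then $[x,y]$ passes uniformly close to both of them, in that order. In particular, let $y\in A'$ and let $x'$ be the projection of $x$. Then $[x,y]$ passes close to $x'$, so $\mathsf D(x',y)\le\mathsf D(x,y)+\mathrm{const}$. As $f'$ is loxodromic, a bound on $\mathsf D(x,y)$ gives a bound on $d(x',y)$.

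Take $o\in A'$. Suppose that $\mathsf D(go,o)$ and $\mathsf D(gf^no,f'^mo)$ stay bounded while $n,m\to\infty$. Then $go$ and $gf^no$ project close to $o$ and $f'^mo$. So the geodesic $g[o,f^no]$, which follows $gA$, passes close to $o$ and then to $f'^mo$. This contradicts inequivalence in $\Delta$. The same argument with $g=1$, applied to $f^{\pm1}$ and $f'^{\pm1}$, shows that $f$ and $f'$ are independent for $\mathsf D$. Hence Theorem \ref{thm:bf} applies.
\end{proof}

We end with three examples that show the role of the hypotheses.

\begin{rem}
Inequivalence cannot be dropped from Theorem \ref{thm:bf}. The group $\mathrm{PSL}_2(\mathbb R)$ acts on the hyperbolic plane with independent loxodromic elements, and each of its elements is a square.
\end{rem}

\begin{rem}
Theorem \ref{thm:qe} does not extend to the groups of Theorem \ref{thm:bf}. The direct sum of infinitely many copies of $\BZ\times F_2$ maps onto $F_2$, so Theorem \ref{thm:bf} applies to it. Its centre is defined by a positive formula. Any finite set of constants is fixed by an endomorphism that sends a central element to a non-central one. So the centre is not Diophantine.
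\end{rem}

\begin{rem}
In Theorem \ref{thm:bf} it is not enough that a subgroup of finite index acts. Let $G=(F_2\times F_2)\rtimes\BZ/2\BZ$, where the involution exchanges the factors. Consider the positive sentence
$$
\forall x_1,x_2\ \exists y_1,y_2,z_1,z_2,s\ \Bigl(\bigwedge_{i=1,2}x_i^2=y_i\,sz_is^{-1}\ \wedge\bigwedge_{u,v\in\{y_1,y_2,z_1,z_2\}}[u,svs^{-1}]=1\Bigr).
$$
It holds in $G$: take $y_i,z_i$ in the first factor and let $s$ be the involution. In a free group it would force $x_1^2$ and $x_2^2$ to commute, since commutation of non-trivial elements is transitive. So $G$ has non-trivial positive theory, while its subgroup $F_2\times F_2$ of index two has trivial positive theory.

The group $G$ is large, and hence SQ-universal \cite{Neu}. This gives a negative answer to the question in \cite{CGN} whether all SQ-universal groups have trivial positive theory. It also shows that the remark on large groups in the introduction of the arXiv version of \cite{CGN} does not hold as stated.
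\end{rem}

\section*{Appendix: Test sets in direct products}

Say that a group has \emph{finite test sets} if for every positive formula $\Phi(x,Z)$ the equivalence in Theorem \ref{thm:test} holds for some finite set $D$. It is enough to check this for Diophantine $\Phi$. Indeed, by induction every positive formula is then equivalent to a Diophantine formula with constants.

\begin{corapp}
Every partially commutative group has finite test sets. In particular, every positive formula is equivalent in it to a Diophantine formula with constants.
\end{corapp}

\begin{proof}
Such a group is a finite direct product of copies of $\BZ$ and of torsion-free acylindrically hyperbolic groups \cite{Osin}. The latter are covered by Theorem \ref{thm:test}. Let $\Phi=\Psi_1\vee\dots\vee\Psi_s$ with $\Psi_i$ primitive.

In $\BZ$, the set $\{x:\Psi_i(x,z)\}$ is empty or a coset of a subgroup $m_i\BZ$, where $m_i\ge0$ does not depend on $z$. Let $m$ be the product of the non-zero $m_i$, and let $D=\{1,\dots,(s+1)m\}$. Suppose that $\Phi(\,\cdot\,,z)$ holds on $D$. Each residue class modulo $m$ has $s+1$ elements in $D$. So it meets one of the cosets with $m_i\ne0$, and is therefore contained in it. Thus $D$ is a test set.

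Finally, suppose that $G_1$ and $G_2$ have finite test sets. Choose finite sets $D_1\subset G_1$ and $D_2\subset G_2$ that serve for all the formulas $\bigvee_{i\in I}\Psi_i$, $I\subset\{1,\dots,s\}$. A primitive formula holds in $G_1\times G_2$ if and only if it holds in both coordinates. Suppose that $\Phi(\,\cdot\,,z)$ fails at $(g_1,g_2)$. Let $I$ be the set of those $i$ for which $\Psi_i$ fails in the first coordinate; the other $\Psi_i$ fail in the second. Then all $\Psi_i$ with $i\in I$ fail at some $d_1\in D_1$, and all $\Psi_i$ with $i\notin I$ fail at some $d_2\in D_2$. Hence $\Phi(\,\cdot\,,z)$ fails at $(d_1,d_2)$, and $D_1\times D_2$ is a test set.
\end{proof}

\end{document}
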